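\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\def\R{\mathbb R}
\def\p{\partial}
\def\e{\epsilon}
\def\Op{\operatorname{Op}}
\def\Re{\operatorname{Re}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[3D gravity waves above a flat bottom]{Global solutions for 3D gravity water waves above a flat bottom under a KP-critical smallness condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global regularity for the 3D finite depth gravity water waves system for small smooth data under one low-frequency condition: each frequency sector of radius $\theta$ and aperture $\theta$ carries energy at most $\e^2\theta$. No localization and no negative Sobolev norm is needed, the total energy may be large, and the high order energy stays bounded. In particular, all axisymmetric data that are small in a Sobolev space of high order give global solutions.
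\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the stability of a three dimensional layer of water at rest above a flat bottom. The flow is irrotational, gravity is present, and surface tension is absent.

The bottom mainly affects long waves. They all travel at nearly the same speed, so their quadratic interactions are nearly resonant. X.~Wang \cite{W} proved global regularity for small localized data, whose long wave content is very weak. We ask how strong the long waves may be. We show that it is enough to prevent their energy from concentrating in narrow beams.

\subsection{Gravity water waves system above a flat bottom}
The fluid occupies $\{-1<y<h(t,x)\}$, $x\in\R^2$, and the gravity constant is $1$. Let $\psi$ be the surface trace of the velocity potential and $G(h)$ the Dirichlet--Neumann operator. The equations are
\be\label{ww}
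\p_th=G(h)\psi,\qquad \p_t\psi=-h-\tfrac12|\nabla\psi|^2+\tfrac12(1+|\nabla h|^2)B^2,\qquad
B=\frac{G(h)\psi+\nabla h\cdot\nabla\psi}{1+|\nabla h|^2}.
\ee
Set $\Lambda=\sqrt{|D|\tanh|D|}$ and $u=h+i\Lambda\psi$. For solutions of small amplitude, the conserved energy is comparable to $\|u\|_{L^2}^2$.

\subsection{Previous results}
For the local theory, see Lannes \cite{L1,L2} and Alazard--Burq--Zuily \cite{ABZ}. In infinite depth, Germain--Masmoudi--Shatah \cite{GMS} and Wu \cite{Wu} obtained global solutions for small localized data. Zheng \cite{Zh} reduced the weight to any positive power of $|x|$. Ifrim--Pineau--Tataru \cite{IPT} recently removed it, at low regularity.

In finite depth the quadratic terms lose their null structure at low frequency. The main theorem of \cite{W}, which builds on \cite{W0}, assumes that $(h_0,\Lambda\psi_0)$ is small in $H^{1000+1/2}\times H^{1000}$, that $\widehat u_0$ is small in $L^\infty$, and that $u_0$ is small in a space with weight $|x|$. It gives global existence, a $t^{-1}$ decay estimate, scattering, and an $O(t^\delta)$ bound for the high norm. We know of no later improvement in the literature.

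Long, nearly unidirectional waves are modeled by the KP-II equation. For this equation, Hadac--Herr--Koch \cite{HHK} proved small data scattering in the critical space $\dot H^{-1/2,0}$, and Chen \cite{Ch} treated large localized data by inverse scattering. Koch--Li \cite{KL} used spaces built from frequency sectors for the 3D KP-II equation.

\subsection{Main result}
For $0<\theta\le1$ and $\omega\in\mathbb S^1$, let
\[
\Delta(\theta,\omega)=\big\{\theta\le|\xi|\le2\theta,\ \big|\xi/|\xi|-\omega\big|\le\theta\big\},\qquad
\|f\|_Z=\sup_{\theta,\omega}\theta^{-1/2}\|\widehat f\|_{L^2(\Delta(\theta,\omega))}.
\]
The high order energy is
\[
\mathcal E_N=\sum_{|\alpha|=N}\|\p^\alpha h\|_{L^2}+\|\p^\alpha\psi-B\p^\alpha h\|_{H^{1/2}}.
\]

\begin{theorem}\label{main}
For every integer $N\ge1000$ there is $\bar\e>0$ with the following property. If $(h_0,\Lambda\psi_0)\in H^{N+1/2}\times H^N$ and
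\be\label{data}
\|\nabla h_0\|_{H^{N-1/2}}+\|\nabla\Lambda\psi_0\|_{H^{N-1}}+\|u_0\|_Z\le\e_0\le\bar\e,
\ee
then \eqref{ww} has a unique global solution, and
\be\label{concl}
\sup_{t\ge0}\big(\mathcal E_N(t)+\|u(t)\|_Z\big)+\|u\|_{L^4([0,\infty);W^{N-201,4})}\lesssim\e_0 .
\ee
In particular, $\|u(t)\|_{W^{N-3,\infty}}\to0$ as $t\to\infty$. If in addition $\|\widehat u_0\|_{L^2(\Delta(\theta,\omega))}\le C\theta^{1/2+\delta}$ for some $C,\delta>0$ and all $\theta,\omega$, then $e^{it\Lambda}u(t)$ converges in $H^{N-1}$.
\end{theorem}

\begin{corollary}\label{cor}
Let $(h_0,\Lambda\psi_0)$ be small in $H^{N+1/2}\times H^N$. The solution is global if the data are radial. It is also global if any one of the following is small:
\[
\|(x\wedge\nabla)u_0\|_{L^2},\quad \|\langle x\rangle^{1/4}u_0\|_{L^2},\quad \|u_0\|_{L^{3/2}},\quad \|u_0\|_{\dot H^{-1/2}},\quad \sup_{|\xi|\le2}|\xi||\widehat u_0(\xi)|.
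\]
\end{corollary}
\begin{proof}
The sector $\Delta(\theta,\omega)$ has dimensions $\theta\times\theta^2$. To bound the $Z$-norm in the first three cases, use respectively $H^1(\mathbb S^1)\subset L^\infty$, the embedding $H^{1/4}(\R)\subset L^4$ in the short direction, and the Hausdorff--Young inequality. The last two cases are immediate. Radial data fall under the first.
\end{proof}

\begin{remark}
The data of \cite{W} satisfy all the hypotheses of Theorem \ref{main}, with $\delta=1$. The theorem also covers $\widehat u_0=\e|\xi|^{-1}\mathbf 1_{r<|\xi|<1}$ uniformly in $r$, although the energy tends to infinity as $r\to0$. We claim no decay rate. None holds in this class even for the linear flow, which preserves the $Z$-norm.
\end{remark}

\begin{remark}
We do not decide whether every small Sobolev datum gives a global solution. To see what is left, take $u_0=\theta^2f(\theta x_1,\theta^2x_2)$ with $\widehat f\in C_c^\infty(\{\xi_1>0\})$ and $\theta\to0$. This is the KP-II regime. The Sobolev norms are $O(\theta^{1/2})$, while $\|u_0\|_Z\sim_f1$. Any weakening of the exponent $1/2$ in $Z$, or of the exponents $1/4$ and $3/2$ in Corollary \ref{cor}, would therefore admit KP-II profiles of arbitrary size.
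\end{remark}

\subsection{Summary of the local results}
Put $V=\nabla\psi-B\nabla h$ and $\mathfrak a=1+\p_tB+V\cdot\nabla B$. We use two standard facts \cite{L1,L2,ABZ}.

First, data with $u\in L^2$, $\mathcal E_N<\infty$, $\inf(1+h)>0$ and $\inf\mathfrak a>0$ have a unique local solution in this class. It continues as long as these bounds hold uniformly, and it retains any higher regularity of the data.

Second, write \eqref{ww} as $\p_t(h,\psi)=\mathcal F(h,\psi)$ and let $\Sigma(f,g)=(f,g-Bf)$. Along a solution,
\be\label{lin}
\Sigma(\p_t-d\mathcal F)=\mathcal L\Sigma,\qquad
\mathcal L(f,g)=\big(\p_tf+\nabla\cdot(Vf)-G(h)g,\ \p_tg+V\cdot\nabla g+\mathfrak af\big).
\ee

\subsection{Some properties of the Dirichlet--Neumann operator}
Flatten the domain by $y=z+(1+z)h$, $-1<z<0$. The Dirichlet form then has matrix $1+A$, where
\[
A=\begin{pmatrix}h\,\mathrm{Id}&-(1+z)\nabla h\\-(1+z)\nabla h^T&\frac{(1+z)^2|\nabla h|^2-h}{1+h}\end{pmatrix}.
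\]
Let $\mathcal H\psi=\nabla_{x,z}\frac{\cosh((1+z)|D|)}{\cosh|D|}\psi$. Let $\mathbb P$ be the orthogonal projection onto gradients of functions that vanish at $z=0$. The gradient $\mathbf v$ of the potential satisfies $\mathbf v-\mathcal H\psi=\mathbb P\mathbf v$ and $\mathbb P(1+A)\mathbf v=0$. Hence
\be\label{DN}
G(h)=\mathcal H^*(1+A)(1+\mathbb PA)^{-1}\mathcal H .
\ee
Here $\mathcal H=\mathcal H_1\cdot\nabla$, and $\mathcal H_1$ is a Fourier multiplier with an $L^2_z$-valued symbol in the standard class $S^{-1/2}$, smooth also at $\xi=0$. The multiplier $\mathbb P$ has an operator-valued symbol in $S^0$, because $\|(i\xi f,\p_zf)\|_{L^2_z}\gtrsim\langle\xi\rangle\|f\|_{L^2_z}$ when $f(0)=0$.

\subsection{Main ideas of the proof of Theorem \ref{main}}
After rescaling, each sector carries a small KP-II type wave. The difficulty is that $Z$ gives no summability over sectors or over scales. Three observations address this.

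First, waves in distant sectors interact weakly. We measure this with Strichartz norms in null frames, as used for wave maps by Tataru \cite{T}, and with an overlap count like the one for the cone multiplier \cite{M}.

Second, very long waves produce phase shifts whose sum may diverge. We put these shifts into the phase of a parametrix, in the spirit of Rodnianski--Tao \cite{RT}. Only derivatives of the phase enter the estimates, and these are summable.

Third, waves escape from slowly moving curves. We turn this into a ghost weight in the sense of Alinhac \cite{A}. Together with a normal form \cite{S}, it bounds the high order energy. The idea of closing energy estimates by bilinear $L^2_{t,x}$ bounds comes from \cite{IT,IPT}.

\subsection{The outline of this paper}
Section \ref{s2} defines a space-time norm $X$, reduces the theorem to two propositions, and proves a linear estimate. Section \ref{s3} draws consequences from the bootstrap assumption. Sections \ref{s4} and \ref{s5} improve the $X$-norm bound. Section \ref{s6} treats the remainder and the energy. The appendix analyzes the phases.

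\section{Notation and Some Lemmas}\label{s2}
\subsection{Notation}
The parameters $\mu,\theta,\nu,\sigma,K,D$ are dyadic, except that $D$ denotes $-i\nabla$ in multipliers. We write $\|\cdot\|_p$ for the space-time $L^p$ norm. The frequency $\zeta=(\tau,\xi)$ corresponds to $e^{i(x\cdot\xi-t\tau)}$, and its \emph{modulation} is $|\tau-\Lambda(\xi)|$.

Fix a smooth even cutoff $\varphi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. It defines Littlewood--Paley projections $P_\mu$ and modulation cutoffs
\[
Q_{\le\sigma}=\varphi((\tau-\Lambda(\xi))/\sigma),\qquad Q_{>\sigma}=1-Q_{\le\sigma},\qquad Q_\sigma=Q_{\le\sigma}-Q_{\le\sigma/2}.
\]

Let $\theta_0=2^{-10}$. For each $\theta\le\theta_0$, divide $\mathbb S^1$ into $1/\theta$ equal arcs $I$, with centers $\omega_I$, and write $|I|=\theta$. Let $P_I$ be an associated smooth angular partition of unity. Put
\[
d(I,J)=|I|+|J|+|\omega_I-\omega_J|,\qquad I\prec J\iff d(I,J)\le C_0|J|,
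\]
where $C_0$ is a large absolute constant. For $|I|=\theta$ define
\[
\Pi_{\theta,I}=P_\theta P_IQ_{\le\theta^3},\qquad \Pi_{\mu,I}=P_\mu P_I(Q_{\le\mu\theta^2}-Q_{\le\mu\theta^2/4})\quad(\mu<\theta).
\]
Let $\pi_{\mu,I}$ be the support of the symbol and $u_{\mu,I}=\Pi_{\mu,I}u$. By telescoping,
\[
P_\mu u=\sum_{|I|\ge\mu}u_{\mu,I}+u_{\mu,*},\qquad u_{\mu,*}=P_\mu Q_{>\mu\theta_0^2}u\qquad(\mu\le\theta_0).
\]
We will choose a large constant $M$, and then small constants $c_1,c_2,\theta_*,\bar\e$, in this order. We fix
\[
s=N-200,\qquad \beta=0.95,\qquad\gamma=0.96 .
\]

\subsection{Reduction of the system}
Let $U=(h,\nabla\psi,\Lambda^2\psi)=\Re(\mathbf m(D)u)$, where $\mathbf m=(1,\xi/\Lambda,-i\Lambda)$. We write $U_{\mu,I}=\Re(\mathbf m(D)u_{\mu,I})$, $U_\mu=P_\mu U$, and so on. Modulation cutoffs are understood to act on $u$. With $L=\p_t+i\Lambda$, the usual expansion of $G(h)$ \cite{W0} gives
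\be\label{eq}
Lu=\mathcal N=\mathsf D(U\otimes U)+\mathsf D'R,\quad
\mathsf D(U\otimes U)=-\nabla\cdot(h\nabla\psi)-\Lambda^2(h\Lambda^2\psi)+\tfrac i2\Lambda\big((\Lambda^2\psi)^2-|\nabla\psi|^2\big).
\ee
Here $R$ is at least cubic. By \eqref{DN}, the entries of $\mathsf D'$, like those of $\mathsf D$, are combinations of $\p_j,\Lambda,\Lambda^2$.

For a real vector field $a=(a_1,a',a_4)$, put
\[
\mathcal Q(a,v)=\tfrac12\mathsf D\big(a\otimes\mathbf m(D)v+\mathbf m(D)v\otimes a\big).
\]
If $a$ is constant, then $\mathcal Q(a,\cdot)$ has the \emph{purely imaginary} symbol
\be\label{imag}
i\,a\cdot\mathfrak q(\xi)=-i\Big(a_1\frac{|\xi|^2-\Lambda^4}{2\Lambda}+a'\cdot\xi\Big).
\ee

\subsection{Charts and function spaces}
The \emph{chart of an arc} $J$, with $|J|=\theta$ and $\omega_J=\omega$, is
\[
(t',x')=\big(\theta^3t,\ \theta(\omega\cdot x-t),\ \theta^2\omega^\perp\cdot x\big),\qquad f=\theta^2f'.
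\]
The dual variable is $\zeta'=(\theta^{-3}(\tau-\xi\cdot\omega),\theta^{-1}\xi\cdot\omega,\theta^{-2}\xi\cdot\omega^\perp)$, and we set $|\zeta|_J=|\zeta'|$. The \emph{chart of a shell} $K$ is $(t',x')=(K^{1/2}t,Kx)$, $f=Kf'$. In each chart, $L$ is a constant multiple of $\p_{t'}+i\Omega(D')$ for some real symbol $\Omega$.

Call $(p,q)$ admissible if $1/p+1/q=1/2$ and $p,q\le100$. The smallest admissible exponent is $p_0=100/49$. For $e\in\R^2$ with $|e|\le1$, put
\[
\|f\|_{p,q;e}=\|f(t+e\cdot x,x)\|_{L^p_tL^q_x},\qquad \delta_J(e)=(|J|^2+1-e\cdot\omega_J)^{1/2}.
\]
Let $\|f\|_{\Gamma_K}$ be the supremum of $\|f(t,x(t))\|_{L^2_t}$ over Lipschitz curves with $|\dot x|\le c_0\min(1,K^{-1/2})$, where $c_0$ is a small absolute constant. Taking suprema over admissible $(p,q)$ and $|e|\le1$, define
\begin{align*}
\|f\|_{S_J}&=\sup\delta_J(e)^{2/q-2/p}\|f\|_{p,q;e}+|J|^{-1}\|f\|_{\Gamma_1}+\|f\|_{L^\infty L^2},\\
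\|f\|_{S_K}&=\sup K^{-3/(2p)}\|f\|_{p,q;e}+K^{-3/4}\|f\|_{\Gamma_K}+\|f\|_{L^\infty L^2}.
\end{align*}

The weights disappear in the charts. Indeed, in the chart of $J$ the gradient of $t-e\cdot x$ has length $\sim\theta^{-3}\delta_J(e)^2$. A change of variables gives
\[
\|f\|_{S_J}\sim\theta^{1/2}\|f'\|_S,\qquad \|f\|_2=\theta^{-1}\|f'\|_2,
\]
and likewise $\|f\|_{S_K}\sim\|f'\|_S$ in a shell chart. Here $S$ consists of $L^\infty L^2$, of mixed norms in the orthonormal frames adapted to the planes $t-e\cdot x=\mathrm{const}$, and of $L^2$ norms along the curves with respect to arclength. We write $\|F\|_*$ for the supremum of $|\iint F\bar g|$ over all $g$ whose mixed norms in the chart are at most $1$.

H\"older's inequality in the frame $e=\omega_I$ gives
\be\label{bil}
\|fg\|_2\le\|f\|_{p_0,100;\omega_I}\|g\|_{100,p_0;\omega_I}\lesssim\Big(\frac{|I|}{|J|+|\omega_I-\omega_J|}\Big)^{\gamma}\|f\|_{S_I}\|g\|_{S_J}.
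\ee
In the chart of $J$, the symbol of $\Pi_{\mu,J}$ is a bump function adapted to a ball of radius $O(\lambda)$, where $\lambda=\mu/\theta$. So its kernel is bounded in $L^1$. For $g$ with spectrum in $\pi_{\mu,J}$, Bernstein's inequality gives
\be\label{bern}
\|g\|_{p,q;e}\lesssim\theta^{3/2}\lambda^{1-1/q}\delta_J(e)^{2/p-2/q}\|g\|_2,\qquad \|g\|_{\Gamma_1}\lesssim\theta^{5/2}\lambda\|g\|_2 .
\ee
The first bound also holds for $(p,q)=(\infty,2)$.

\subsection{Bootstrap assumption and proof of the main theorem}
Fix $\kappa\in[0,1/100]$ such that $\|\widehat u_0\|_{L^2(\Delta(\theta,\omega))}\le2\e_0\theta^{1/2+\kappa}$ for all $\theta,\omega$. We may always take $\kappa=0$. Under the scattering hypothesis we take $\kappa>0$, which is possible by interpolation. The constants below do not depend on $\kappa$.

Let $\|u\|_X$ be the least $\e$ such that, for all $|I|=\theta\le\theta_0$ and $K>\theta_0$,
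\begin{align}
\|u_{\theta,I}\|_{S_I}+\|P_\theta P_Iu\|_{L^\infty L^2}&\le\e\theta^{\kappa+1/2},\tag{X1}\\
\sup_\sigma(\sigma/\theta^3)^\beta\|Q_{>\sigma}u_{\theta,I}\|_2&\le\e\theta^{\kappa-1},\tag{X2}\\
\Big(\sum_{\mu<\theta}\|u_{\mu,I}\|_2^2\Big)^{1/2}&\le\e\theta^{\kappa-1},\tag{X3}\\
\|P_Ku\|_{S_K}+K^{-1}\sup_{\sigma\le1}\sigma^\beta\|Q_{>\sigma}P_Ku\|_2&\le\e K^{-s},\tag{X4}\\
\||D|^{-1}Lu\|_{L^2H^{s+38}}&\le\e.\tag{X5}
\end{align}
Extend a solution on $[0,T]$ by free waves, and set $R=0$ outside $[0,T]$. Then $Lu=\chi\mathcal N$ on $\R^3$, where $\chi=\mathbf 1_{[0,T]}(t)$. The bootstrap assumption is
\be\label{boot}
\|u\|_X+\sup_{[0,T]}\mathcal E_N\le\e_1:=\e_0^{5/6}.
\ee
We abbreviate $\e_\theta=\e_1\theta^\kappa$.

\begin{proposition}\label{PX}
Under \eqref{boot}, $\|u\|_X\lesssim\e_0$.
\end{proposition}
\begin{proposition}\label{PE}
Under \eqref{boot}, a smooth solution satisfies $\sup_{[0,T]}\mathcal E_N\lesssim\e_0$.
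\end{proposition}
These are proved in Sections \ref{s3}--\ref{s5} and in Section \ref{s6}, respectively.

\begin{proof}[Proof of Theorem \ref{main}]
First truncate the high frequencies of the data, so that the solution is smooth. For $T=0$ the extension is a free wave, and Lemma \ref{par} with $\phi=0$ gives $\|u\|_X\lesssim\e_0$. Also $\mathcal E_N(0)\lesssim\e_0$.

Changing $T$ to $T'$ adds the Duhamel integral of $\mathbf 1_{[T,T']}\mathcal N$, where $|D|^{-1}\mathcal N\in L^\infty H^{N-10}$. By the free estimates, its $X$-norm is $O(|T'-T|^{1/2})$. So the left side of \eqref{boot} is continuous in $T$. The two propositions, conservation of energy and the local theory now give a global solution satisfying \eqref{concl}. The bounds are uniform, and we remove the truncation by compactness and uniqueness.

A uniformly continuous function in $L^4_{t,x}$ tends to zero uniformly as $t\to\infty$. Interpolation gives the stated decay. Scattering is proved in subsection \ref{scat}.
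\end{proof}

\subsection{A linear estimate}\label{slin}
Work in the chart of an arc $J$ with $\theta\le\theta_*$, or of a shell $K>\theta_*$, and drop the primes. Let $P$ be $P_\theta P_J$ or $P_K$. Let $\widetilde P$ be a real spatial multiplier equal to $1$ near the support of $P$, and let $\mathcal K$ be a compact set slightly larger than its support.

By Lemmas \ref{A1} and \ref{A3}, $\Omega$ is smooth and $|\det\nabla^2\Omega|\gtrsim1$ on $\mathcal K$, uniformly in the chart. We modify $\Omega$ away from $\mathcal K$ so that it belongs to $C_c^\infty$.

The rays $\pm(1,\nabla\Omega(\xi))$, $\xi\in\mathcal K$, make an angle $\gtrsim1$ with the planes and with the chords of the curves in $S$. For an arc, this holds for the planes because $1-e\cdot\nabla\Lambda\sim\delta_J(e)^2$, and for the chords because they lie within $O(\theta)$ of the $x_1$-axis. For a shell, it holds because $1-\Lambda'\gtrsim1$ and $c_0$ is small.

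\begin{lemma}\label{par}
Let $\phi(t,x,\xi)$ be real, with $\nabla_{t,x}\phi$ and its derivatives of size $O(\e_1)$. Put
\[
\Phi=x\cdot\xi-t\Omega(\xi)+\phi,\qquad E(t)f=(2\pi)^{-2}\int e^{i\Phi}\widetilde P(\xi)\widehat f(\xi)\,d\xi .
\]
Then $E(t)E(t)^*-\widetilde P^2$ has kernel $O(\e_1\langle x-y\rangle^{-10})$. Moreover, with $r=p_0'<2$,
\[
\|E(t)f(t)\|_S\lesssim\|f\|_{V^r},\qquad\Big\|\int_0^tE^*F\Big\|_{V^r}\lesssim\|F\|_* ,
\]
where $f$ is continuous with values in $L^2$, and $\|f\|_{V^r}$ is its supremum plus its $r$-variation.
\end{lemma}
\begin{proof}
Let $\ell=|(t,x)-(t',y)|$. All $\xi$-derivatives of $\phi(t,x,\xi)-\phi(t',y,\xi)$ are $O(\e_1\ell)$. By stationary phase, the kernel of $E(t)E(t')^*$ is $O(\langle\ell\rangle^{-1})$. It decays rapidly in directions away from the rays. Applying this to $\vartheta\phi$ and differentiating in $\vartheta\in[0,1]$ gives the first claim.

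By $TT^*$, the rapid decay gives $L^2$ bounds for $Ef$ on every plane and every curve in $S$. The $\langle\ell\rangle^{-1}$ bound and the Hardy--Littlewood--Sobolev inequality then give the mixed norms in every frame. Thus $\|Ef\|_S\lesssim\|f\|_{L^2}$ for constant $f$.

All exponents in $S$ are at least $2$, so this bound extends to step functions with values $f_j$, with right side $(\sum\|f_j\|^2)^{1/2}$. These functions generate the atomic space $U^2$, which contains the continuous $V^r$ functions for $r<2$, up to constants \cite[Corollary 2.6]{HHK}. This proves the second claim. For the third, test $F$ against $\sum\mathbf 1_{[t_j,t_{j+1})}Ef_j$, whose mixed norms are $\lesssim(\sum\|f_j\|^{p_0})^{1/p_0}$.
\end{proof}

Taking $\phi=0$ and superposing modulated free waves gives the first bound below. The second is its dual:
\be\label{mod}
\|Q_\sigma\widetilde Pg\|_S\lesssim\sigma^{1/2}\|g\|_2,\qquad\|Q_\sigma\widetilde PF\|_2\lesssim\sigma^{1/2}\|F\|_* .
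\ee
Since $\chi LH=L(\chi H)-H(0)\delta_0+H(T)\delta_T$, we also have, in a chart or in the original variables,
\be\label{cut}
\|Q_\sigma(\chi LH)\|_2\lesssim\sigma\|H\|_2+\sigma^{1/2}\|H\|_{L^\infty L^2}.
\ee
Write $\|H\|_Y=\|H\|_2+\|H\|_{C_0(\R;L^2)}$, where $C_0$ denotes continuous functions vanishing at infinity.

\begin{lemma}\label{linear}
Let $a$ be real, with spectrum in the set of $\zeta=(\tau,\eta)$ such that
\be\label{nonres}
|\zeta|\le2c_1,\qquad|\tau-\nabla\Omega(\xi)\cdot\eta|\gtrsim|\zeta|\quad\text{for all }\xi\in\mathcal K,
\ee
where $c_1$ is small relative to the implicit constant. Assume that its space-time dyadic pieces satisfy $\|a_\nu\|_4\lesssim\e_1\nu^{1/10}$. Let $\mathcal Q(a,v)$ be a bilinear multiplier with a uniformly smooth symbol, equal to $ia\cdot\mathfrak q(\xi)$ at $\eta=0$, with $\mathfrak q$ real. Suppose that
\be\label{form}
LPu=\chi\big(P\mathcal Q(a,v)+F+LH\big),
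\ee
where $F$ and $H$ have spatial spectrum in the support of $P$. Put
\[
\mathsf A=\|Pu(0)\|_{L^2}+\|F\|_*+\|H\|_Y+\e_1\big(\|v\|_4+\|Lv\|_2+\|P(u-v)\|_2\big).
\]
Then
\[
\|Q_{\le1}Pu\|_S+\|Pu\|_{L^\infty L^2}+\sup_{\sigma\le4}\sigma^\beta\|Q_\sigma Pu\|_2\lesssim\mathsf A .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: a normal form.} Let $\mathcal B(a_\nu,v)$ have a symbol of size $1$, smooth at scale $\nu$ in $\zeta$ and at scale $1$ in $\xi\in\mathcal K$. Define $\mathcal B'$ by dividing this symbol by $i(\Omega(\xi+\eta)-\Omega(\xi)-\tau)$, which has size $\nu$. Then
\[
\mathcal B(a_\nu,v)=L\mathcal B'(a_\nu,v)-\mathcal B'(a_\nu,Lv).
\]
H\"older's inequality and $\|f\|_Y\lesssim\|f\|_2+\|Lf\|_2$ give
\be\label{nf}
\|\mathcal B'(a_\nu,v)\|_Y+\|\mathcal B'(a_\nu,Lv)\|_{4/3}\lesssim\nu^{-9/10}\mathsf A .
\ee

\emph{Step 2: the phase.} Cut off $\mathfrak q$ smoothly inside $\mathcal K$. Solve $(\p_t+\nabla\Omega(\xi)\cdot\nabla_x)\phi_\nu=a_\nu\cdot\mathfrak q(\xi)$ by Fourier division, and put
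\[
\phi=\sum_\nu\big(\phi_\nu(t,x,\xi)-\phi_\nu(0,0,\xi)\big).
\]
Then $\phi$ is real. By \eqref{nonres}, $\nabla_{t,x}\phi$ and its derivatives are $O(\e_1)$ in $(L^4\cap L^\infty)_{t,x}L^\infty_\xi$. Define
\[
l=\big(\p_t+i\Omega(\xi+D_x)-i\Omega(\xi)\big)\phi,\qquad\mathcal A=i\Op(l)^*,
\]
where $\Op$ is the standard quantization in $x$.

As a bilinear multiplier in $a$ and its argument, $\mathcal A$ has symbol $i\mathfrak q(\xi)+O(|\zeta|)$. So the contribution of $a_\nu$ to $P\mathcal Q(a,v)-\mathcal APv$ is $\nu$ times an operator as in Step 1. Summing in $\nu$, we get
\be\label{form2}
LPu=\chi(\mathcal APv+F'+LH'),\qquad\|F'\|_*+\|H'\|_Y\lesssim\mathsf A .
\ee
On $[0,T]$, the function $w=Pu-H'$ solves $Lw=\mathcal Aw+F''$, where $F''=F'+\mathcal A(H'-P(u-v))$. Since $\mathcal A:L^2_{t,x}\to L^{4/3}_{t,x}$ has norm $O(\e_1)$, we have $\|F''\|_*\lesssim\mathsf A$.

\emph{Step 3: the $S$-norm.} Write $\Omega(D)$ and $\Op(l)$ through their rapidly decaying kernels. Expand $e^{i(\phi(x-y)-\phi(x))}$ to first order in the former and to order zero in the latter. This gives
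\[
Le^{i\Phi}=(il+r_1)e^{i\Phi},\qquad\mathcal A^*e^{i\Phi}=(-il+r_2)e^{i\Phi}.
\]
The remainders are quadratic in $l$ and the differences of $\phi$. Hence they and their $\xi$-derivatives are $O(\e_1^2)$ in $L^2_{t,x}L^\infty_\xi$.

Expand $r_1+r_2$ in a Fourier series in $\xi$ near $\mathcal K$. The coefficients $r_{(k)}(t,x)$ satisfy $\sum_k\|r_{(k)}\|_2\lesssim\e_1^2$. For $f=E^*w$, it follows that $\p_tf$ is the sum of $E^*F''$ and of translates of the functions $E^*(\bar r_{(k)}w)$. Lemma \ref{par} gives
\[
\|f\|_{V^r}\lesssim\mathsf A+\e_1^2\|\chi w\|_4 .
\]
Since $\widetilde Pw=w$, the same lemma and a Neumann series give $|w|\lesssim|Ef|+\langle x\rangle^{-10}*|Ef|$. Therefore $\|\chi w\|_S\lesssim\mathsf A$.

Outside $[0,T]$, $Pu$ is a free wave. Also $\|Q_{\le1}(\chi H')\|_S\lesssim\|H'\|_2$ by \eqref{mod}. This proves the first two bounds.

\emph{Step 4: modulations.} In \eqref{form2}, the pieces $a_\nu$ with $\nu\le\sigma^{1/2}$ contribute $O(\sigma^{1/20}\mathsf A)$ in $L^2$. Apply \eqref{nf} to the other pieces, and then use \eqref{mod} and \eqref{cut}. We obtain
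\[
\sigma\|Q_\sigma Pu\|_2\lesssim(\sigma^{1/20}+\sigma^{1/2}\sigma^{-9/20})\mathsf A.\qedhere
\]
\end{proof}

\section{The Set-up of the $X$-norm Estimate}\label{s3}

From now on we assume \eqref{boot}. We decompose $U$ into \emph{blocks}:
\[
v_I=U_{|I|,I},\qquad b_I=\sum_{\mu<|I|}U_{\mu,I},\qquad b_*=\sum_{\mu\le\theta_0}U_{\mu,*},\qquad U_K\ \ (K>\theta_0).
\]
We call the first two kinds \emph{arc blocks}. By (X1), (X3) and \eqref{bern}, for $|I|=\theta$,
\be\label{piece}
\|U_{\mu,I}\|_{S_I}\lesssim\e_\theta\mu^{1/2},\qquad\|U_{\mu,I}\|_{\Gamma_1}\lesssim\e_\theta\mu\theta^{1/2},\qquad\|b_I\|_2\lesssim\e_\theta/\theta .
\ee
By (X5), $\|b_*\|_2\lesssim\e_1$ and $\|U_{\mu,*}\|_{L^\infty L^2}\lesssim\e_1\mu^{1/2}$. The bounds of this section hold equally for the corresponding pieces of $u$.

\subsection{Summing over sectors}
\begin{lemma}\label{sum}
Fix $J$, and let $\mathcal I$ be any family of arcs with $|I|\ge\mu$ and $d(I,J)\lesssim D$. Then
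\[
\Big\|\sum_{I\in\mathcal I}U_{\mu,I}\Big\|_{L^pL^q}\lesssim\e_\mu\mu^{1/2}(D/\mu)^\alpha,
\]
where $\alpha=0.27,\ 0.32,\ 0.43,\ 0.5$ for $(p,q)=(4,4),\ (5,\frac{10}3),\ (\frac{10}3,5),\ (\infty,2)$, respectively.
\end{lemma}
\begin{proof}
It suffices to prove the bound $\e_\theta\mu^{1/2}n^\alpha$, $n=D/\theta$, for arcs of one length $\theta$ lying in a quarter circle. Let $f_I$ be a component of $\mathbf m(D)u_{\mu,I}$, divided by $\e_\theta\mu^{1/2}$.

For dyadic $j\lesssim n$, there are $O(nj)$ pairs with $d(I,I')\sim j\theta$. Each satisfies $\|f_If_{I'}\|_2\lesssim j^{-\gamma}$ by \eqref{bil}. We claim that a given $\zeta$ lies in the spectrum of $O(j)$ of these products. The direction of $\xi$ leaves $O(j)$ choices for $I$. If $j$ is large and $\vartheta$ is the signed angle from $\omega_I$ to $\omega_{I'}$, then
\[
\frac{\tau-\xi\cdot\omega_I}{\xi\cdot\omega_I^\perp}=\tan\frac\vartheta2+O(\theta).
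\]
This leaves $O(1)$ choices for $I'$ and proves the claim. By Plancherel's theorem,
\[
\Big\|\sum f_I\Big\|_4^2\lesssim\sum_j(j\cdot nj)^{1/2}j^{-\gamma}\lesssim n^{0.54}.
\]
The $L^\infty L^2$ bound $n^{1/2}$ follows from orthogonality. The triangle inequality gives the bound $n$ in $L^{p_0}L^{100}$. The remaining two cases follow by interpolation.
\end{proof}

Take $D=1$ in Lemma \ref{sum}, and sum the second bound of \eqref{piece}. For $\mu\le\theta_0$ we get
\be\label{low}
\|U_\mu\|_{L^pL^q}\lesssim\e_\mu\mu^{1/2-\alpha},\qquad\|U_\mu\|_{\Gamma_1}\lesssim\e_1\mu^{1/2}.
\ee
For $K>\theta_0$, (X4), the bound on $\mathcal E_N$ and interpolation give
\be\label{high}
\|U_K\|_4\lesssim\e_1K^{1-s},\qquad\|U_K\|_{L^\infty L^2}\lesssim\e_1K^{1-N},\qquad\|U_K\|_{L^5L^{10/3}}\lesssim\e_1K^{-s-39}.
\ee

\subsection{The size of the solution in a chart}
Let $|J|=\theta$. Let $\Psi^J_\nu$ be the multiplier $\varphi(|\zeta|_J/\nu)$, and put $\wp=\theta^{-4}(\tau^2-\Lambda(\xi)^2)$.

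\begin{lemma}\label{chart}
Let $\widetilde U$ be any sum of arc blocks, possibly together with $b_*$. For $\nu\lesssim1$, with norms taken in the chart of $J$,
\[
\|\Psi^J_\nu\widetilde U\|_4\lesssim\e_\theta\nu^{1/5},\qquad\|\Psi^J_\nu\widetilde U\|_{L^5L^{10/3}}\lesssim\e_\theta .
\]
For each $c>0$, the part of $\Psi^J_\nu\widetilde U$ with spectrum in $\{|\wp|\ge c|\zeta|_J^2\}$ has $L^2$ norm $\lesssim_c\e_\theta$.
\end{lemma}
\begin{proof}
There are $O(1)$ arcs of each length with $J\prec I$, and they have $|I|\gtrsim\theta$. In the chart, $\|b_I\|_2\lesssim\e_{|I|}\theta/|I|$ and $\|b_*\|_2\lesssim\e_1\theta$. These sum to $O(\e_\theta)$, and Bernstein's inequality applies. The blocks $v_I$ with $J\prec I$ contribute only if $|I|\sim\theta$ and $\nu\sim1$, and then (X1) applies.

For the other arcs with $d(I,J)\sim D$, Lemma \ref{A2} restricts us to $\mu\lesssim\nu\theta^3/D^2$. By Lemma \ref{sum}, they contribute $\e_\theta\nu^{1/2-\alpha}(\theta/D)^{1-3\alpha}$. This is summable over $D\gtrsim\theta$, since $\alpha<1/3$ for both norms.

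For the last claim, note that $|\wp|\lesssim\theta^{-4}\mu^2|I|^2$ on $\pm\pi_{\mu,I}$. By Lemma \ref{A2}, only arcs with $d(I,J)\lesssim_c|I|$ contribute. Their blocks $b_I$ are summed as above. Their blocks $v_I$ contribute only if $|I|\sim_c\theta$, and only with modulation $\gtrsim_c\theta^3$, so (X2) applies.
\end{proof}

\subsection{The remainder}
\begin{lemma}\label{rem}
We have $\|R\|_{4/3}\lesssim\e_1^3$. For $|\alpha|\le N-10$, $\p^\alpha R$ is $O(\e_1^3)$ in $L^2_{t,x}$ and in $L^{4/3}_{t,x}+L^{5/3}L^{10/9}$.
\end{lemma}
The proof is postponed to subsection \ref{srem}. It uses only \eqref{boot}, \eqref{low} and \eqref{high}.

Put $F=U\otimes U$. By \eqref{low}, \eqref{high} and (X4), $U$ is $O(\e_1)$ in $L^4_{t,x}$, in $L^{10/3}L^5$ and in $L^\infty L^{12/5}$. Therefore
\be\label{Fglob}
\|F\|_2\lesssim\e_1^2,\qquad\|P_\mu F\|_{L^\infty L^2}\lesssim\e_1^2\mu^{2/3},\qquad\|P_KF\|_2\lesssim\e_1^2K^{-s-39}.
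\ee
Together with Lemma \ref{rem}, this proves (X5) with $\e\lesssim\e_1^2$.

\section{The Improved $X$-norm Estimate: High Modulations}\label{s4}

\subsection{Interactions of distant frequencies}
Fix $J$ with $|J|=\theta\le\theta_*$. Put $\Psi=\Psi^J_M$ and $F^{\rm far}=F-\Psi U\otimes\Psi U$.

\begin{lemma}\label{far}
Let $\lambda=\mu/\theta\le1$. Suppose that $g$ has spectrum in $\pi_{\mu,J}$, and that
\[
\|g\|_{p,q;e}\le\theta^{1/2}\lambda^{1-1/q}\delta_J(e)^{2/p-2/q}
\]
for all admissible $(p,q)$ and $|e|\le1$. Then $|\iint\bar gF^{\rm far}|\lesssim\e_1\e_\theta\lambda^{1/25}$.
\end{lemma}
\begin{proof}
Expand both factors into blocks. A pair of blocks contributes only if their spectra contain $\zeta_1,\zeta_2$ with $\zeta=\zeta_1+\zeta_2\in\pi_{\mu,J}$ and $|\zeta_1|_J,|\zeta_2|_J\ge M/2$. We discard all other pairs. Since $\Psi$ has an integrable kernel, the products with and without $\Psi$ obey the same estimates, and we omit $\Psi$.

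The pairs containing $b_*$ contribute at most $C\e_1^2\|g\|_4\lesssim\e_1^2\theta^{1/2}\lambda^{3/4}$.

Consider a pair of arc blocks, with arcs $I_1,I_2$. By Lemma \ref{A2}, $d(I_i,J)\gtrsim M^{1/3}\theta$, so $I_i\not\prec J$. By the same lemma, we may label the pair so that $J\prec I_1$ or $I_2\prec I_1$. Fix such a labeling for each pair, and call the second block a \emph{partner} of the first. In both cases $|\zeta|_{I_1}\lesssim1$. Write $\theta_1=|I_1|$, $D\sim d(I_1,J)$ and $n=D/\theta_1$. Then
\be\label{y}
y:=\mu D^2/\theta_1^3=n^3\mu/D\sim|\zeta|_{I_1}\lesssim1 .
\ee
For given $n$ and $D$ there are $O(n)$ arcs $I_1$.

\emph{Case 1: the first block is $b_{I_1}$.} Let $\widetilde U$ be the sum of its partners. If $n\lesssim1$, we may replace $\widetilde U$ by $\Psi^{I_1}_C\widetilde U$. Lemma \ref{chart} and the $L^4$ bound for $g$ then give
\be\label{case1}
\|g\widetilde U\|_2\lesssim\e_1(\mu\theta_1)^{1/2}n^{-\gamma}.
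\ee
If $n$ is large, all partners have $I_2\prec I_1$ and $|\omega_{I_2}-\omega_J|\sim D$. There are $O(\theta_1/\theta_2)$ of them with $|I_2|=\theta_2$. By \eqref{bil} in the frame $\omega_{I_2}$, each contributes $\e_1(\mu\theta_2)^{1/2}(\theta_2/D)^\gamma$. Since $\gamma>1/2$, summation gives \eqref{case1} again.

We put $b_{I_1}$ in $L^2$. The total for given $n$ and $D$ is at most a constant times
\[
\e_1\e_D\,n^{1-\gamma}(\mu/\theta_1)^{1/2}=\e_1\e_D\,n^{-\gamma}y^{1/2}\lesssim\e_1\e_D\,n^{-0.21}(\mu/D)^{1/4}.
\]
The sum over $n\gtrsim1$ and $D\ge\theta$ is $O(\e_1\e_\theta\lambda^{1/4})$.

\emph{Case 2: the first block is $v_{I_1}$.} From \eqref{y} and $\mu\lesssim M^{-1/3}D$, we get $\mu\ll\theta_1$ and $\mu D\ll\theta_1^2$. Thus $\xi$ is small in the chart of $I_1$, and the two inputs have nearly opposite spatial frequencies and opposite signs of $\tau$. We must therefore estimate integrals $\iint\bar gf_1\bar f_2$, where $f_1,f_2$ are the two corresponding pieces of $\mathbf m(D)u$.

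By Lemma \ref{A1}, and since $g$ has modulation $\lesssim\mu\theta^2\ll\mu D^2$, the signed modulations of $f_1$ and $f_2$ differ by an amount $\sim\mu D^2\lesssim\theta_1^3$. This has two consequences. First, $|I_2|\sim d(I_1,I_2)\sim\theta_1$, so there are $O(1)$ partners. Second, for $\sigma=c\mu D^2$ with $c$ small,
\[
\iint\bar gf_1\bar f_2=\iint\bar g\,(Q_{>\sigma}f_1)\bar f_2+\iint\bar g\,(Q_{\le\sigma}f_1)\overline{Q_{>\sigma}f_2}.
\]

The cutoff $Q_{\le\sigma}$ can be removed from the last integral. For a fixed frequency of $f_2$, its symbol is a function of $\zeta$. In the chart of $I_1$, this function is smooth at scale $y$, and $|\zeta|\lesssim y$. Expand it in a Fourier series in $\zeta$. The result is a summable series of terms in which $g$ is translated and a bounded multiplier acts on $Q_{>\sigma}f_2$.

Now (X2), (X3) and \eqref{bil} in the frame $\omega_J$ give
\[
\|Q_{>\sigma}f_i\|_2\lesssim\e_D\theta_1^{-1}y^{-\beta},\qquad
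\|gf_i\|_2\lesssim\e_1(\theta\theta_1)^{1/2}(\theta/D)^\gamma\lambda^{0.99}.
\]
Since $y=\lambda n^3\theta/D$, the total for given $n$ and $D$ is at most a constant times
\[
\e_1\e_D\,n^{3/2-3\beta}(\theta/D)^{1/2+\gamma-\beta}\lambda^{0.99-\beta}=\e_1\e_D\,n^{-1.35}(\theta/D)^{0.51}\lambda^{1/25}.
\]
This sums to the required bound.

\emph{Case 3: one block is $U_K$, and the other is not $b_*$.} Since $\theta_*\ll\theta_0$, the other input also has spatial frequency $\sim K$. So there are $O(1)$ possible blocks. By Lemma \ref{A1}, one input has modulation $\gtrsim\mu$. The argument of Case 2, with $\sigma=c\mu$ and (X4), gives
\[
\e_1^2K^{-1}\mu^{-\beta}\theta^{1/2+\gamma}\lambda^{0.99}=\e_1^2K^{-1}\theta^{0.51}\lambda^{1/25}.
\]
This is summable over $K>\theta_0$.
\end{proof}

\subsection{The estimate (X3)}
\begin{lemma}\label{quad}
For $|J|=\theta\le\theta_0$ and $\mu\le\theta$, put $H_{\mu,J}=L^{-1}P_\mu P_JQ_{>\mu\theta^2}F$. Then
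\begin{gather*}
\sum_{\mu\le\theta}\Big(\|P_\mu P_JQ_{\le\mu\theta^2}F\|_2^2+(\mu\theta^2)^2\|H_{\mu,J}\|_2^2\Big)\lesssim(\e_1\e_\theta\theta)^2,\\
\|H_{\mu,J}\|_{C_0(\R;L^2)}\lesssim\e_1\e_\theta\mu^{-1/2}(\mu/\theta)^{1/25}.
\end{gather*}
\end{lemma}
\begin{proof}
We first show that
\be\label{PiF}
\sum_{\mu\le\theta}\|\Pi_{\mu,J}F\|_2^2\lesssim(\e_1\e_\theta\theta)^2,\qquad
\|\Pi_{\mu,J}F\|_{L^\infty L^2}\lesssim\e_1\e_\theta\theta^2\mu^{1/2}\lambda^{1/25}.
\ee
For $\theta>\theta_*$ this follows from \eqref{Fglob}. Let $\theta\le\theta_*$. By duality, \eqref{bern} and Lemma \ref{far},
\[
\|\Pi_{\mu,J}F^{\rm far}\|_2\lesssim\e_1\e_\theta\theta\lambda^{1/25},
\]
which implies both bounds for $F^{\rm far}$. By Lemma \ref{chart}, $\Psi U\otimes\Psi U$ is $O(\e_\theta^2)$ in $L^2\cap L^{5/2}L^{5/3}$ in the chart. Bernstein's inequality from $L^{5/2}L^{5/3}$ to $L^\infty L^2$ gains $\lambda^{3/5}$. This proves \eqref{PiF}.

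Now $P_\mu P_JQ_{\le\mu\theta^2}$ is the sum of $P_J\Pi_{\mu,I}$ over $\mu\le|I|\le\theta$. These terms are almost orthogonal, and $O(\theta/\theta')$ arcs of each length $\theta'$ occur. Similarly, $P_\mu P_JQ_{>\mu\theta^2}$ is the sum of $P_JP_\mu Q_{>\mu\theta_0^2}$ and of $O(1)$ terms $P_J\Pi_{\mu,I}$ for each length $\theta'>\theta$. On these terms $L^{-1}$ costs $\mu^{-1}$ and $(\mu\theta'^2)^{-1}$, respectively. Apply \eqref{Fglob} and \eqref{PiF}, and sum the geometric series in $\theta'$.
\end{proof}

For $\mu<\theta$, the equation gives
\[
\|u_{\mu,J}\|_2\lesssim\theta^{-2}\big(\|\Pi_{\mu,J}(\chi F)\|_2+\|\Pi_{\mu,J}(\chi R)\|_2\big).
\]
Write $P_\mu P_JF=P_\mu P_JQ_{\le\mu\theta^2}F+LH_{\mu,J}$. By \eqref{cut} and Lemma \ref{quad}, the first norm is $O(\e_1\e_\theta\theta)$ in $\ell^2_\mu$. By Bernstein's inequality and Lemma \ref{rem}, the second is $O(\e_1^3(\mu\theta)^{3/4})$. Thus (X3) holds with $\e\lesssim\e_1^2$.

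\section{The Improved $X$-norm Estimate: Low Modulations}\label{s5}

It remains to improve (X1), (X2) and (X4). We bring the equation into the form \eqref{form}.

\subsection{When $|J|=\theta\le\theta_*$}
We work in the chart of $J$. Call a term \emph{acceptable} if it equals $F_1+LH_1$ with $\|F_1\|_*+\|H_1\|_Y\lesssim\e_1\e_\theta$. A term localized by $P$ is acceptable if it is $O(\e_1\e_\theta)$ in $L^{4/3}$. It is also acceptable if it has this size in $L^2$ and has modulation $\gtrsim1$.

The contribution of $R$ is acceptable, since its $L^{4/3}$ norm in the chart is $O(\e_1^3\theta^{1/2})$. Next,
\[
PF=P(\Psi U\otimes\Psi U)+PQ_{\le1}F^{\rm far}+PQ_{>1}F-PQ_{>1}(\Psi U\otimes\Psi U).
\]
The last three terms are acceptable by Lemmas \ref{far}, \ref{quad} and \ref{chart}, respectively.

Use smooth even multipliers to split $\Psi U=a+U^\sharp+b$, as follows.
\begin{itemize}
\item $a$ is the part with $|\zeta|\le2c_1$ in the cone $\mathcal C$ of Lemma \ref{A3}.
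\item $U^\sharp$ is the part with $|\zeta|\ge c_1$ and $|\wp|\le2c_2$.
\item $b$ is the rest. On its spectrum, $|\wp|\gtrsim|\zeta|^2$.
\end{itemize}
By Lemmas \ref{chart} and \ref{A3}, all three parts are $O(\e_\theta)$ in $L^4$, we have $\|b\|_2\lesssim\e_\theta$, and $a$ satisfies the hypotheses of Lemma \ref{linear}.

Products containing $b$ lie in $L^{4/3}$ and are acceptable. The term $P(a\otimes a)$ vanishes. By Lemma \ref{A3}, $P(U^\sharp\otimes U^\sharp)$ has modulation $\ge c_2$, so it is acceptable.

Only the products of $a$ with $U^\sharp$ remain. Put $v=\widetilde P\Psi u$. Then
\[
\|\widetilde PU^\sharp-\tfrac12\mathbf m(D)v\|_2\lesssim\e_\theta .
\]
Indeed, the difference consists of $\widetilde Pb$ and of a piece of $\bar u$ that belongs to $b_*$, since $\tau>0$ on every $\pi_{\mu,I}$ in the original variables. Hence $P\mathcal N-P\mathcal Q(a,v)$ is acceptable. The rescaled symbol of $\mathcal Q$ is uniformly smooth and satisfies \eqref{imag}.

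Finally, $\widetilde Pu$ consists of $O(1)$ pieces $u_{|I|,I}$ with $|I|\sim\theta$, and of a part that is $O(\e_\theta)$ in $L^2$. By (X1) and (X2), since $\beta<1$ and $M$ is large,
\[
\|v\|_4+\|Lv\|_2+\|P(u-v)\|_2\lesssim\e_\theta .
\]
Lemma \ref{linear} applies with $\mathsf A\lesssim(\e_0+\e_1^2)\theta^\kappa$. This gives (X1) and (X2) with $\e\lesssim\e_0$.

\subsection{When $K>\theta_*$}
Constants may now depend on $\theta_*$. Norms are taken in the original variables unless stated otherwise. Let $c$ be small depending on $\theta_*$, and let $\nu_0=c\max(1,K)^{-13}$. Define
\[
a=\sum_{\mu\le\nu_0}\ \sum_{\mu\le|I|\le c}U_{\mu,I},\qquad U^\sharp=\Re\big(\mathbf m(D)P_{>\nu_0}Q_{\le c\nu_0}u\big),\qquad b=U-a-U^\sharp .
\]
From (X3), (X5), Lemma \ref{sum} and the interpolation used in \eqref{high},
\begin{gather*}
\|b\|_2+\|(a,b,U^\sharp)\|_{L^4\cap L^{10/3}L^5}\lesssim\e_1K^{13},\\
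\|P_{>K/16}b\|_2\lesssim\e_1K^{-s-23},\qquad\|P_{>K/16}U^\sharp\|_{L^5L^{10/3}}\lesssim\e_1K^{-s-39}.
\end{gather*}

In each product in $P_KF$, one factor has frequency $\gtrsim K$. So the products containing $b$ are $O(\e_1^2K^{-s-10})$ in $L^{4/3}+L^{10/7}L^{5/4}$, and both spaces are dual to admissible ones.

Next consider $U^\sharp\otimes U^\sharp$, and the product of $a$ with the half of $U^\sharp$ that comes from $\bar u$. After applying $P_K$, these are $O(\e_1^2K^{-s-26})$ in $L^2$. By Lemma \ref{A1}, they have modulation $\gtrsim\nu_0$. Hence they equal $LH$ with $\|H\|_Y\lesssim\e_1^2K^{-s-13}$.

The remaining term is $P_K\mathcal Q(a,Q_{\le c\nu_0}v)$, with $v=\widetilde Pu$. Dropping the modulation cutoff produces a term like those containing $b$. The multiplier $\mathsf D$ and the passage to the chart each cost at most one power of $K$. With Lemma \ref{rem}, we obtain \eqref{form} with $\mathsf A\lesssim(\e_0+\e_1^2)K^{-s}$.

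We still have to check the hypotheses on $a$. The symbol of $\mathcal Q$ has order $3/2$, so it is uniformly smooth in the chart if we use $Ka$ as the potential. On the spectrum of $a$ we have $|\tau|=(1+O(c^2))|\eta|$ and $|\eta|\lesssim c$, while $1-\Lambda'\gtrsim1$ on the shell. This gives \eqref{nonres}, with a radius as small as needed. The chart frequency $\nu$ corresponds to $\mu\sim K^{1/2}\nu\le\nu_0$. So Lemma \ref{sum} gives, in the chart,
\[
\|Ka_\nu\|_4\lesssim\e_1K^{13/8}\mu^{0.23}\lesssim\e_1K^{13/8-1.69+0.05}\nu^{1/10}\lesssim\e_1\nu^{1/10}.
\]

Lemma \ref{linear} now controls the modulations $\lesssim1$ in the chart. Larger modulations are controlled by \eqref{mod} and the improved (X5). This proves (X4) with $\e\lesssim\e_0$. Taking $K=\theta$, it also proves (X1) and (X2) for $\theta_*<\theta\le\theta_0$. Proposition \ref{PX} follows.

\subsection{Scattering}\label{scat}
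Let $\kappa>0$ and $T=\infty$, and fix one of the charts above. By Lemma \ref{sum}, \eqref{low} and Bernstein's inequality, $\|a_\nu\|_\infty\le C\nu^{1+\kappa}$, with $C$ depending on the chart. Hence $\sum\phi_\nu$ converges uniformly, together with its derivatives, and we may take this sum as $\phi$ in Lemma \ref{linear}.

Each $\phi_\nu$ lies in $L^4$ and has bounded spectrum, so it tends to zero as $t\to\infty$. Thus $E(t)-e^{-it\Omega}\widetilde P\to0$ in operator norm. The function $f=E^*w$ has finite $r$-variation, so it converges in $L^2$. Also $H'(t)\to0$. Therefore $e^{it\Lambda}Pu(t)$ converges in $L^2$.

Since $\|P_\mu u\|_{L^\infty L^2}\lesssim\mu^\kappa$ and $u$ is bounded in $H^{N-1/2}$, the full profile converges in $H^{N-1}$.

\section{Remainder Estimate and the Energy Estimate}\label{s6}

In this section $t\in[0,T]$, and $\|\cdot\|$ is the $L^2_x$ norm.

\subsection{Proof of Lemma \ref{rem}}\label{srem}
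With $\mu_-=\min(\mu,1)$, define
\[
k_\mu(x)=\mu_-^2\langle\mu_-x\rangle^{-3},\qquad\rho^2=\sum_\mu(\mu^{-1/10}+\mu^{N+20})\,k_\mu*|U_\mu|^2 .
\]
By \eqref{low} and (X4), $\rho$ is $O(\e_1)$ in $L^4_{t,x}\cap L^{10/3}L^5\cap L^\infty_{t,x}$. We have $\langle x\rangle^{-3}*\rho^2\lesssim\rho^2$. Also $|m(D)U|\lesssim\rho$ for every symbol $m$ of order at most $N/2+8$ that satisfies Mikhlin bounds near the origin.

A \emph{weight} is a function $\varpi>0$ with $|\p^\alpha\varpi|\lesssim\varpi$ and $\varpi(x)\lesssim\langle x-y\rangle^{C}\varpi(y)$. Examples are $k_\mu*f$ for nonzero $f\ge0$, and powers of $\rho$. Put $\|f\|_{k,\varpi}=\|\varpi f\|_{H^k}$.

Multipliers with standard symbols act on these spaces as they do on $H^k$. Multiplication by $A$ has norm $O(\e_1)$ for $|k|\le N-1$, so $(1+\mathbb PA)^{-1}$ is bounded. Moreover, $\|Af\|_{k,\varpi}\lesssim\|f\|_{k,\rho\varpi}$ for $|k|\le N/2+6$.

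Let $f$ be one of $G(h)\psi$, $B$, $V$, $\mathfrak a-1$, $\p_t\psi$, $R$, and let $f_{\ge n}$ be its part of degree at least $n$ in $U$. Expand \eqref{DN}, take $\varpi=\rho^{-n}\langle x-x_0\rangle^{-2}$, and use Sobolev embedding. This gives
\be\label{pw}
|\p^\alpha f_{\ge n}|\lesssim\rho^n\qquad(n\le3,\ |\alpha|\le N/2).
\ee
For $|\alpha|\le N-10$, apply Leibniz' rule to the same expansion. At most one factor in each term receives more than $N/2$ derivatives. Hence
\[
|\p^\alpha R|\lesssim\rho^2(\rho+\varrho),\qquad\varrho(x)=\|\langle\cdot-x\rangle^{-2}P_{>1}U\|_{H^{N-1}}.
\]
Since $\varrho=O(\e_1)$ in $L^\infty_t(L^2\cap L^\infty)$, H\"older's inequality proves Lemma \ref{rem}. \qed

\subsection{Reduction to a cubic equation}
We call $\mathfrak p(x,\xi)$ a \emph{symbol of order $m$} if
\[
\mathfrak p=\mathfrak p_0(\xi)+\mathfrak p_1(D_x,\xi)U+\mathfrak p_2,
\]
where $\mathfrak p_0$ and $\rho^{-2}\mathfrak p_2$ belong to $S^m$, and $\mathfrak p_1(\eta,\xi)$ is smooth, of class $S^m$ in $\xi$, and of polynomial growth in $\eta$. The number of derivatives used below, and the degrees of growth, are independent of $N$ and well below $500$. So \eqref{pw} supplies enough regularity.

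Let $\mathcal D^m$ be the class of operators $\Op(\mathfrak p_1(D_x,\xi)\nabla U)+\mathcal O$, with $\mathfrak p_1$ as above and $\|\mathcal Of\|_{k-m,\varpi}\lesssim\|f\|_{k,\rho^2\varpi}$ for bounded $k$. The first order remainders in the usual composition and adjoint formulas contain an $x$-derivative of a symbol. Therefore
\be\label{calc}
\Op(\mathfrak p)\Op(\mathfrak p')-\Op(\mathfrak p\mathfrak p')\in\mathcal D^{m+m'-1},\qquad\Op(\mathfrak p)^*-\Op(\mathfrak p^*)\in\mathcal D^{m-1}.
\ee
This also holds for operator-valued symbols. Applied to \eqref{DN}, it gives
\[
G(h)-\Op(\mathfrak g)\in\mathcal D^0,\qquad\mathfrak g=\mathcal H(\xi)^*(1+A)(1+\mathbb P(\xi)A)^{-1}\mathcal H(\xi).
\]
The symbol $\mathfrak g$ is real, even in $\xi$, and comparable to $\Lambda(\xi)^2$.

Let $\tilde{\mathfrak g}=\mathfrak g+\varphi(16|\xi|)$, and let $\tilde\Lambda^2$ be its value at $h=0$. Put
\[
Y^\alpha=(h_\alpha,\psi_\alpha)=\Sigma\p^\alpha(h,\psi),\qquad
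W=\big(\sqrt{\mathfrak a}\,h_\alpha+i\Op(\sqrt{\tilde{\mathfrak g}})\psi_\alpha\big)_{|\alpha|=N}.
\]
By ellipticity, $\|W\|\sim\mathcal E_N$, and the same equivalence holds with weights. Moreover,
\be\label{ell}
\|h\|_{N,\varpi}+\|U\|_{N-1,\varpi}\lesssim\|\varpi W\|+\|\varpi\rho\| .
\ee
Call a function $\mathcal R$ \emph{cubic} if $\|\rho^{-1}\mathcal R\|\lesssim\|\rho W\|+\|\rho^2\|$. Define
\[
\mathcal T_0=i\Op\big(V\cdot\xi+\sqrt{\mathfrak a\tilde{\mathfrak g}}-\tilde\Lambda\big),\qquad\mathcal T=\tfrac12P_{>1}(\mathcal T_0-\mathcal T_0^*)P_{>1}.
\]
The operator $\mathcal T$ is skew-adjoint, of order one, with coefficients of size $\rho$.

\begin{lemma}\label{cubic}
Uniformly in $K\ge16$, there are $n_\pm$ with $\rho^{-1}n_\pm\in S^0$ such that
\[
\widetilde W=P_{>K}W+\Op(n_+)W+\Op(n_-)\overline W
\]
has spectrum in $\{|\xi|\ge1/2\}$, and $(L+\mathcal T)\widetilde W$ is cubic.
\end{lemma}
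\begin{proof}
\emph{Step 1: differentiation.} Let $\Sigma_j(f,g)=(0,-f\p_jB)$. By \eqref{lin},
\[
\Sigma[\p_j,d\mathcal F]=[\mathcal L,\p_j-\Sigma_j]\Sigma .
\]
Applying $\p^\alpha$ to \eqref{ww}, with $|\alpha|=N$, we get
\be\label{Yeq}
\mathcal LY^\alpha=\sum_j\alpha_j[\mathcal L,\p_j-\Sigma_j]Y^{\alpha-e_j}+\Sigma\mathcal F_\alpha .
\ee
Here $\mathcal F_\alpha$ collects the terms in which no factor receives more than $N-2$ derivatives. Direct computation gives
\[
[\mathcal L,\Sigma_j](f,g)=\Big(G(h)(f\p_jB),\ \big(\p_jB\,\nabla\cdot V-(\p_t+V\cdot\nabla)\p_jB\big)f-\p_jB\,G(h)g\Big).
\]
So the matrix $[\mathcal L,\p_j-\Sigma_j]$ has entries in $\mathcal D^1$, and its lower left entry is in $\mathcal D^0$. It thus maps $H^1\times H^{3/2}$ to $L^2\times H^{1/2}$, with weights.

For $|\alpha'|=N-1$ we have $\p_iY^{\alpha'}=Y^{\alpha'+e_i}-(0,\p_iB\,\p^{\alpha'}h)$. Hence $Y^{\alpha'}$ is the sum of a multiplier of order $-1$ applied to the $Y^\alpha$, a smoothing multiplier applied to $\nabla U$, and a quadratic term. By \eqref{ell}, the last one makes a cubic contribution.

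The quadratic part of $\mathcal F_\alpha$ is a sum of terms $m(D)(\p^{\alpha'}U\cdot\p^{\alpha''}U)$, with $\alpha'+\alpha''=\alpha$ and $2\le|\alpha'|,|\alpha''|\le N-2$. Here $m$ has order $1$ in the first component and order $0$ in the second. In the rest of $\Sigma\mathcal F_\alpha$, the highest factor is at worst $\p^{N-2}\nabla(h,\psi)$, which \eqref{ell} controls in $H^1$. Since $\mathcal H^*$ has order $1/2$, this rest obeys the cubic bound in $H^{1/2}$.

\emph{Step 2: symmetrization.} Up to $O(\rho^2)$, $\p_tU$ is a smooth multiplier applied to $\nabla U$. So time derivatives of our symbols give operators in the classes $\mathcal D^m$. From \eqref{calc} and \eqref{Yeq},
\be\label{Weq}
(\p_t+i\tilde\Lambda+\mathcal T_0)W=-\sqrt{\mathfrak a}\,\varphi(16|D|)(\psi_\alpha)_\alpha+\text{quadratic}+\text{cubic}.
\ee
Each quadratic term is a smooth bilinear multiplier of one of two types. It acts either on $(\nabla U,W^\pm)$, with order $0$ in the second input, or on $(\nabla U,\nabla U)$, with order at most $N-2$ in the larger frequency. Here $W^+=W$ and $W^-=\overline W$.

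Apply $P_{>K}$. By \eqref{calc}, both $\mathcal TP_{>K}-P_{>K}\mathcal T_0$ and $P_{>K}\sqrt{\mathfrak a}\,\varphi(16|D|)$ belong to $\mathcal D^0$. All quadratic terms now have output frequency at least $1$, and an input of frequency at least $4$.

Modulo quadratic terms, $P_{>1}\nabla U$ is a multiplier of order $2-N$ applied to $W^\pm$, and $P_{\le2}W$ is a smoothing multiplier applied to $\nabla U$. Exchanging the inputs where necessary, we arrive at
\[
(L+\mathcal T)P_{>K}W=\sum_\pm\Op\big(\mathfrak p_\pm(D_x,\xi)\nabla U\big)W^\pm+\text{cubic},
\]
where $\mathfrak p_\pm(\eta,\xi)$ has order $0$ and is supported in $\{|\xi|,|\xi+\eta|\ge1/2\}$.

\emph{Step 3: the normal form.} Write $U=\sum_{\iota=\pm}\mathbf m_\iota(D)u^\iota$, and define
\[
n_\pm=\sum_\iota n_{\pm,\iota}(D_x,\xi)u^\iota,\qquad
n_{\pm,\iota}(\eta,\xi)=-\frac{\mathfrak p_\pm(\eta,\xi)\,(\eta\otimes\mathbf m_\iota(\eta))}{\Lambda(\xi+\eta)\mp\Lambda(\xi)-\iota\Lambda(\eta)} .
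\]
By Lemma \ref{A1}, the denominator has modulus $\gtrsim\min(1,|\eta|)$. For $n_-$, its modulus is also $\gtrsim(\langle\xi\rangle/\langle\eta\rangle)^{1/2}$. Thanks to the factor $\eta$, the quotients satisfy Mikhlin bounds at $\eta=0$. Thus $\rho^{-1}n_+\in S^0$ and $\rho^{-1}n_-\in S^{-1/2}$.

By construction, the quadratic terms cancel in $(L+\mathcal T)\widetilde W$. Three kinds of terms remain.
\begin{itemize}
\item In $n_\pm$, $u$ is replaced by $\mathcal N$. Because of the derivative in \eqref{eq}, the low-frequency kernel is $O(\langle x\rangle^{-3})$. So the resulting symbol is $O(\rho^2)$.
\item $\Op(n_\pm)$ acts on the right side of \eqref{Weq} and on $(\mathcal T-\mathcal T_0)W$, or on their conjugates. The linear term vanishes by the support condition, and the others are cubic.
\item The terms $[\mathcal T,\Op(n_+)]W$ and $(\mathcal T\Op(n_-)-\Op(n_-)\overline{\mathcal T})\overline W$. In the second, the real vector field $V\cdot\nabla$ appears in a commutator, and the part of order $1/2$ is compensated by $n_-$. So both operators have order $0$ and size $\rho^2$.
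\end{itemize}
All these terms are cubic.
\end{proof}

\subsection{A bilinear estimate and the proof of Proposition \ref{PE}}
\begin{lemma}\label{ghost}
We have $\mathsf B:=\|\rho W\|_{L^2([0,T]\times\R^2)}\lesssim\e_1^2$.
\end{lemma}
\begin{proof}
Fix $\mu$. Put $\mathsf c=c_0\min(1,\mu^{-1/2})$ and $\mathsf A_\mu=\e_1^2\min(\mu,\mu^{5-2s})$. Define
\[
\Theta_0(t,x)=\sup\Big\{\int_0^t|U_\mu(t',x(t'))|^2dt':\ x(t)=x,\ |\dot x|\le\mathsf c\Big\}.
\]
The $\Gamma_\mu$ bounds in \eqref{low} and (X4) apply also to $\mu^{-1}\nabla U_\mu$, by translation invariance. So $\Theta_0$ is Lipschitz, and $\Theta_0+|\nabla_{t,x}\Theta_0|\lesssim\mathsf A_\mu$. Extending a curve by a short segment shows that, almost everywhere,
\[
\p_t\Theta_0\ge|U_\mu|^2+\mathsf c|\nabla\Theta_0|.
\]

Let $\Theta=k_\mu*\Theta_0$. Then $\dot\Theta=\p_t\Theta$ is a weight, or zero, at almost every time. Moreover,
\[
\Theta+\dot\Theta\lesssim\mathsf A_\mu,\qquad k_\mu*|U_\mu|^2\le\dot\Theta,\qquad|\p_x^\alpha\Theta|\lesssim\mathsf c^{-1}\dot\Theta\quad(|\alpha|\ge1).
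\]
The kernel $k$ of $\Lambda P_{>K/4}$ satisfies $\int|y|\langle y\rangle^3|k(y)|\,dy\lesssim K^{-1/2}$. Hence, for $f=P_{>K}W$,
\[
|\langle[\Lambda,\Theta]f,f\rangle|\lesssim K^{-1/2}\mathsf c^{-1}\int\dot\Theta|f|^2 .
\]

Choose $K=C\max(1,\mu)$ with $C$ large, and take $\widetilde W$ from Lemma \ref{cubic}. Both $\widetilde W-P_{>K}W$ and the order zero operator $[\mathcal T,\Theta]$ carry a factor $\rho$. By the Cauchy--Schwarz inequality,
\[
|\langle[i\Lambda+\mathcal T,\Theta]\widetilde W,\widetilde W\rangle|\le\frac12\int\dot\Theta|\widetilde W|^2+C\mathsf c^{-2}\mathsf A_\mu\|\rho W\|^2 .
\]
With $\mathcal R=(L+\mathcal T)\widetilde W$, we have
\[
\frac d{dt}\int\Theta|\widetilde W|^2=\int\dot\Theta|\widetilde W|^2+\langle[i\Lambda+\mathcal T,\Theta]\widetilde W,\widetilde W\rangle+2\Re\langle\Theta\mathcal R,\widetilde W\rangle .
\]
Integrate over $[0,T]$. Since $\mathcal R$ is cubic and $\|\rho\|_4\lesssim\e_1$,
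\be\label{g1}
\iint(k_\mu*|U_\mu|^2)|P_{>K}W|^2\lesssim\langle\mu\rangle\mathsf A_\mu(\e_1^2+\mathsf B^2).
\ee

For the other frequencies, let $W_1=(\p^\alpha h+i\tilde\Lambda\p^\alpha\psi)_\alpha$ be the linear part of $W$. Then $\|P_{\le K}W_1\|_4\lesssim\e_1K^{201}$ by (X4), and $\|P_{\le K}(W-W_1)\|\lesssim K^{1/2}\|\rho W\|$. So
\be\label{g2}
\iint(k_\mu*|U_\mu|^2)|P_{\le K}W|^2\lesssim\e_1^2K^{402}\|U_\mu\|_4^2+K\|U_\mu\|_\infty^2\mathsf B^2 .
\ee
Multiply \eqref{g1} and \eqref{g2} by $\mu^{-1/10}+\mu^{N+20}$ and sum over $\mu$. The sums converge by \eqref{low} and \eqref{high}; the worst power for large $\mu$ is $\mu^{824-N}$. We obtain $\mathsf B^2\lesssim\e_1^2(\e_1^2+\mathsf B^2)$. Since $\mathsf B$ is finite, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PE}]
Take $K=16$ in Lemma \ref{cubic}. Since $i\Lambda+\mathcal T$ is skew-adjoint, Lemma \ref{ghost} gives
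\[
\|\widetilde W(t)\|^2\le\|\widetilde W(0)\|^2+C(\mathsf B+\e_1^2)\mathsf B\lesssim\e_0^2+\e_1^4 .
\]
Proposition \ref{PX} gives $\|P_{\le16}W_1(t)\|\lesssim\e_0$. Therefore
\[
\mathcal E_N(t)\lesssim\|\widetilde W(t)\|+\|P_{\le16}W_1(t)\|+\e_1^2\lesssim\e_0.\qedhere
\]
\end{proof}

\appendix
\section{Analysis of the Phases}

\begin{lemma}\label{A1}
We have $\Lambda'(0)=1$, $\Lambda'(r)\sim\langle r\rangle^{-1/2}$ and $-\Lambda''(r)\sim r\langle r\rangle^{-5/2}$. If $2|\xi|\le|\eta|\lesssim1$, then
\[
\Lambda(\xi)+\Lambda(\eta)-\Lambda(\xi+\eta)\sim|\xi|\big(|\eta|^2+\angle(\xi,\eta)^2\big).
\]
If $\xi_1+\xi_2+\xi_3=0$ and $\max|\xi_i|\gtrsim1$, then $|\Lambda(\xi_1)\pm\Lambda(\xi_2)\pm\Lambda(\xi_3)|\gtrsim\min(1,|\xi_1|,|\xi_2|,|\xi_3|)$.
\end{lemma}
\begin{proof}
The bounds on $\Lambda'$ and $\Lambda''$ are proved in \cite[Lemma A.4]{W}, along with
\[
\Lambda(r)+\Lambda(r')-\Lambda(r+r')\sim\Lambda(r')\min(r,1)^2\qquad(0\le r'\le r).
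\]
The last claim follows from this and the monotonicity of $\Lambda$. For the middle one, add $\Lambda(|\xi|+|\eta|)-\Lambda(|\xi+\eta|)\sim|\xi|\angle(\xi,\eta)^2$, as in \cite{W}.
\end{proof}

\begin{lemma}\label{A2}
If $\zeta\in\pm\pi_{\mu,I}$, then $|\zeta|_J\lesssim\mu\,d(I,J)^2/|J|^3$, and the two sides are comparable unless $J\prec I$. If three frequencies $\zeta_i\in\pm\pi_{\mu_i,I_i}$ sum to zero, then $I_i\prec I_j$ for some $i\ne j$.
\end{lemma}
\begin{proof}
On $\pi_{\mu,I}$ we have $\tau=|\xi|(1+O(|I|^2))$. With $\vartheta=\angle(\xi,\omega_J)$, this gives
\[
\tau-\xi\cdot\omega_J=|\xi|\big(1-\cos\vartheta+O(|I|^2)\big),
\]
and the first statement follows.

For the second, suppose that no relation $I_i\prec I_j$ holds. Put $g_{ij}=\tau_i\tau_j-\xi_i\cdot\xi_j$ and $d_{ij}=d(I_i,I_j)$. Then $|g_{ij}|\sim\mu_i\mu_jd_{ij}^2$ for $i\ne j$, while $|g_{ii}|\lesssim\mu_i^2|I_i|^2$. Hence
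\[
\frac{|g_{11}g_{23}^2|}{|g_{12}g_{23}g_{13}|}\lesssim|I_1|^2\Big(\frac1{d_{12}}+\frac1{d_{13}}\Big)^2\lesssim C_0^{-2}.
\]
The other terms of $\det(g_{ij})$ that contain a diagonal entry are similarly small. So the term $2g_{12}g_{23}g_{13}$ dominates, and the $\zeta_i$ are linearly independent. This is a contradiction.
\end{proof}

\begin{lemma}\label{A3}
In the chart of an arc of small length $\theta$, the following hold uniformly.
\begin{enumerate}
\item $\Omega$ is smooth and $|\det\nabla^2\Omega|\sim1$ on $\mathcal K$.
\item There is a symmetric conic neighborhood $\mathcal C$ of $\{2\tau\eta_1=\eta_2^2\}$ on which $|\tau-\nabla\Omega(\xi)\cdot\eta|\gtrsim|\zeta|$ for all $\xi\in\mathcal K$. Outside any fixed conic neighborhood of that cone, $|\wp|\gtrsim|\zeta|^2$ for small $|\zeta|$.
\item Given $M$ and $c_1$, there is $c_2>0$ such that the following holds for small $\theta$. If $c_1\le|\zeta_i|\le2M$ and $|\wp(\zeta_i)|\le2c_2$ for $i=1,2$, and $\zeta_1+\zeta_2=(\tau,\xi)$ with $\xi\in\mathcal K$, then $|\tau-\Omega(\xi)|\ge c_2$.
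\end{enumerate}
\end{lemma}
\begin{proof}
As $\theta\to0$, $\Omega$ converges smoothly on $\mathcal K\subset\{\xi_1>0\}$, and $\wp$ on compact sets, to the KP-II symbols
\[
\Omega_0=\frac{\xi_2^2}{2\xi_1}-\frac{\xi_1^3}6,\qquad\wp_0=2\tau\xi_1-\xi_2^2+\frac{\xi_1^4}3 .
\]
Since $\det\nabla^2\Omega_0=-1$, we get (1).

On the cone $2\tau\eta_1=\eta_2^2$, either $\eta=0$ or
\[
\tau-\nabla\Omega_0(\xi)\cdot\eta=\frac{\eta_1}2\Big(\xi_1^2+\Big(\frac{\xi_2}{\xi_1}-\frac{\eta_2}{\eta_1}\Big)^2\Big)\ne0 .
\]
Compactness gives the first part of (2). The second part follows from $\wp(\tau,\eta)=2\tau\eta_1-\eta_2^2+\theta^2\tau^2+O(|\eta|^4)$.

If (3) fails, then in the limit two nonzero points of $\{\wp_0=0\}$ have their sum on the graph of $\Omega_0$ over $\mathcal K$. The set $\{\wp_0=0\}$ is the union of the graph of $\Omega_0$ and the $\tau$-axis. Neither point lies on the axis, since otherwise the graph would contain two points above the same $\xi$. So both lie on the graph. This contradicts
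\[
\Omega_0(\xi)+\Omega_0(\eta)-\Omega_0(\xi+\eta)=\frac{\xi_1\eta_1}{2(\xi_1+\eta_1)}\Big((\xi_1+\eta_1)^2+\Big(\frac{\xi_2}{\xi_1}-\frac{\eta_2}{\eta_1}\Big)^2\Big)\ne0.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABZ} T. Alazard, N. Burq, C. Zuily, \emph{On the Cauchy problem for gravity water waves}, Invent. Math. 198 (2014), 71--163.
\bibitem{A} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001).
\bibitem{Ch} X. Chen, \emph{Scattering for the KP-II equation}, arXiv:2610.13753.
\bibitem{GMS} P. Germain, N. Masmoudi, J. Shatah, \emph{Global solutions for the gravity water waves equation in dimension 3}, Ann. of Math. 175 (2012).
\bibitem{HHK} M. Hadac, S. Herr, H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009); arXiv:0708.2011.
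\bibitem{IPT} M. Ifrim, B. Pineau, D. Tataru, \emph{Rough global solutions for 3D gravity waves with nonlocalized data}, arXiv:2611.36584.
\bibitem{IT} M. Ifrim, D. Tataru, \emph{Global solutions for cubic quasilinear Schr\"odinger flows in two and higher dimensions}, arXiv:2404.09970.
\bibitem{KL} H. Koch, J. Li, \emph{Global well-posedness and scattering for small data for the 3-d KP-II Cauchy problem}, arXiv:1608.06730.
\bibitem{L1} D. Lannes, \emph{Well-posedness of the water-waves equations}, J. Amer. Math. Soc. 18 (2005), 605--654.
\bibitem{L2} D. Lannes, \emph{The Water Waves Problem}, Math. Surveys Monogr. 188, Amer. Math. Soc., 2013.
\bibitem{M} G. Mockenhaupt, \emph{A note on the cone multiplier}, Proc. Amer. Math. Soc. 117 (1993).
\bibitem{RT} I. Rodnianski, T. Tao, \emph{Global regularity for the Maxwell--Klein--Gordon equation with small critical Sobolev norm in high dimensions}, Comm. Math. Phys. 251 (2004).
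\bibitem{S} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{T} D. Tataru, \emph{On global existence and scattering for the wave maps equation}, Amer. J. Math. 123 (2001).
\bibitem{W0} X. Wang, \emph{On 3D water waves system above a flat bottom}, arXiv:1508.06223.
\bibitem{W} X. Wang, \emph{Global solution for the 3D gravity water waves system above a flat bottom}, arXiv:1508.06227.
\bibitem{Wu} S. Wu, \emph{Global wellposedness of the 3-D full water wave problem}, Invent. Math. 184 (2011).
\bibitem{Zh} F. Zheng, \emph{Long-term regularity of 3D gravity water waves}, arXiv:1910.01912.
\end{thebibliography}
\end{document}
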